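\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{Res}{Theorem}
\newtheorem{CorRes}{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemme}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\Per}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\title{The isoperimetric problem of complex and quaternionic projective spaces up to a fixed fraction of the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
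\maketitle

\noindent{\sc abstract}. We prove that geodesic balls are the only isoperimetric regions of $\C P^n$ up to $23\%$ of the total volume, and of $\Hq P^n$ up to $30\%$ of the total volume, for every $n\geq3$. Passing to complements, this confirms the conjecture of Berger on isoperimetry in projective spaces on $46\%$, respectively $60\%$, of the range of volumes, independently of the dimension. The main step is a sharp rigidity theorem: a stable constant mean curvature hypersurface is a geodesic sphere as soon as its mean curvature exceeds that of the thinnest stable tube around a projective line. We also deduce a sharp isoperimetric inequality for circled sets in Gauss space. The conjecture remains open for the intermediate volumes.

\bigskip
\centerline{{\bf AMS subject classification:} 49Q20, 53A10, 53C35, 53C42.}

\tableofcontents

\section{Introduction}

Mu\~noz Flores and Nardulli \cite{MN} motivate their study of manifolds with Schwarzschild ends by the scarcity of spaces whose isoperimetric regions can be identified. Much has been added since. Large isoperimetric regions of asymptotically flat $3$-manifolds of nonnegative scalar curvature were characterized in \cite{CESY}. Recent preprints treat the rank one symmetric spaces of noncompact type \cite{Kal}, the sub-Riemannian Heisenberg groups \cite{CKL} and the space $\mathrm{Nil}_3$ \cite{EM}.

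The complex and quaternionic projective spaces are among the most basic examples still missing. A conjecture of Berger \cite{Ber} (see also \cite{BZ}, \cite{Ros} and Conjecture 1.1 of \cite{Via}) predicts that the isoperimetric regions of a projective space are tubes around projective subspaces, starting with geodesic balls. For real projective spaces we refer to Ritor\'e and Ros \cite{RR} and to Viana \cite{Via}. In $\C P^n$ and $\Hq P^n$, $n\geq 3$, the only case we know of in the literature is that of very small volumes and their complements. It follows from the work of Nardulli \cite{Nar}, as recalled in \cite{GO}. Like the large volume theorem of \cite{MN}, that result is asymptotic: its threshold is not explicit and may degenerate with the dimension.

In this paper we prove the conjecture on an explicit range of volumes which does not depend on the dimension. We do not settle it for all volumes. Remark \ref{Rem:final} describes what is left.

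\subsection{Finite perimeter sets in projective spaces}

Throughout, $\K$ is $\C$ or $\Hq$, $k=\dim_\R\K\in\{2,4\}$, and $n\geq3$. The space $M=\K P^n$ carries the metric for which the Hopf map from the unit sphere of $\K^{n+1}$ is a Riemannian submersion. Its sectional curvatures lie in $[1,4]$.

\begin{Def}
For a set $\Omega\subset M$ of finite perimeter, $V(\Omega)$ and $\Per(\Omega)$ denote its \textbf{volume} and its \textbf{perimeter}, both divided by the volume of $M$. Sets which differ by a null set are identified. A \textbf{tube} is the set of points at distance less than $r\in(0,\pi/2)$ from a projective subspace $\K P^j$, $0\leq j\leq n-1$.
\end{Def}

Geodesic balls are the tubes with $j=0$, and their complements are the tubes with $j=n-1$. The assumption $n\geq3$ means that there are other tubes besides these.

\subsection{Isoperimetric profile, regularity and stability}

\begin{Def}
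The \textbf{isoperimetric profile} is $I(v)=\inf\{\Per(\Omega):V(\Omega)=v\}$, for $v\in[0,1]$. A set attaining the infimum is an \textbf{isoperimetric region}.
\end{Def}

The shape operator of a hypersurface $\Sigma$ with unit normal $N$ is $A_\Sigma=\nabla N$, and the mean curvature is $H=\tr A_\Sigma$. Boundaries are oriented by the outer normal.

\begin{Def}
A two-sided hypersurface of constant mean curvature is \textbf{stable} if
\[
\int_\Sigma|\nabla f|^2-\big(|A_\Sigma|^2+\Ric(N,N)\big)f^2\geq0
\]
for all $f\in C^\infty_c(\Sigma)$ with $\int_\Sigma f=0$.
\end{Def}

We use the following classical facts. See \cite{Mor} for (i), \cite{MR} for (ii), and \cite{BP}, \cite{Bay} for (iii).

\begin{Thm}\label{Thm:classical}
\begin{enumerate}
\item[(i)] Isoperimetric regions exist for every $v\in(0,1)$. Outside a closed set of Hausdorff dimension at most $\dim M-8$, the boundary of such a region is a smooth stable hypersurface $\Sigma$ of constant mean curvature.
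\item[(ii)] There are $\chi_j\in C^\infty_c(\Sigma)$ with $0\leq\chi_j\leq1$, $\chi_j\to1$ almost everywhere, and $\int_\Sigma|\nabla\chi_j|^2\to0$.
\item[(iii)] The profile $I$ is continuous and concave, and $I(v)=I(1-v)$.
\end{enumerate}
\end{Thm}

\subsection{Main Results}

\begin{Res}\label{Res:iso}
Let $n\geq3$, and put $v_\C=0.23$ and $v_\Hq=0.3$. If $0<v\leq v_\K$, the isoperimetric regions of volume $v$ in $\K P^n$ are exactly the geodesic balls of that volume. If $1-v_\K\leq v<1$, they are exactly the tubes of that volume around projective hyperplanes. In particular, every $\Omega\subset\C P^n$ with $0<V(\Omega)=v\leq0.23$ satisfies
\[
\Per(\Omega)\geq 2n\,v\sqrt{v^{-1/n}-1},
\]
with equality only for geodesic balls.
\end{Res}

The proof rests on a rigidity theorem for stable hypersurfaces, in which the constant is optimal.

\begin{Res}\label{Res:stable}
Let $n\geq3$ and
\[
H_*=2\sqrt{\frac{k(n-1)-1}{2k+1}}.
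\]
Let $\Sigma$ be either a closed two-sided immersed stable hypersurface of $\K P^n$ with constant mean curvature, or the regular part of the boundary of an isoperimetric region. If its mean curvature satisfies $H>H_*$, then $\Sigma$ is a geodesic sphere. On the other hand, there is a tube around $\K P^1$ whose boundary is stable and has mean curvature $H_*$.
\end{Res}

Since $v_\C$ does not depend on $n$, we may let $n\to\infty$. Call $E\subset\C^m$ \emph{circled} if $e^{i\theta}E=E$ for all real $\theta$.

\begin{CorRes}\label{Cor:gauss}
A circled set in $\C^m=\R^{2m}$ of standard Gaussian measure $v\in(0,0.23)$ has Gaussian perimeter at least $v\sqrt{2\log(1/v)}$. Equality holds for the sets $\{|z_1|>r\}$.
\end{CorRes}

This is a complex counterpart of Barthe's problem on centrally symmetric sets \cite{Bar}, which was solved for measures sufficiently close to $0$ or $1$ by Barchiesi and Julin \cite{BJ}.

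\begin{Rem}
Our test functions are quadratic in the position and the normal of the lift of $\Sigma$ to the sphere. They are Hermitian versions of the functions used in $\R P^n$ by do Carmo, Ritor\'e and Ros \cite{dCRR} and by Viana \cite{Via}, although the theorems of these papers are not used. There are two new ingredients. First, the extra terms created by the Hopf fibers combine into a square with the favorable sign (Lemma \ref{Lemma:tests}). Second, the resulting inequalities are governed by the signature of one Hermitian matrix attached to $\Sigma$. If it has one positive eigenvalue, then $\Sigma$ is a geodesic sphere (Lemma \ref{Lemma:one}). If it has more, then $H\leq H_*$ (Lemma \ref{Lemma:two}).

To pass from Theorem \ref{Res:stable} to Theorem \ref{Res:iso} we combine the integral formula of Yano \cite{Yan} with the differential inequality of Bavard and Pansu \cite{BP}. This gives a quantity which is monotone along the profile, as the Hawking mass is in Bray's thesis \cite{Bra}.
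\end{Rem}

\section{Proof of Theorems \ref{Res:iso} and \ref{Res:stable}}

\subsection{Definitions and notations}

Elements of $\K^{n+1}$ are columns, scalars act on the right, and $^*$ is the conjugate transpose. For matrices over $\K$, $\tr$ denotes the real part of the trace. Vectors and matrices carry the real inner products $\ip ab=\re(a^*b)$ and $\ip BC=\tr(B^*C)$. Thus
\begin{equation}\label{Eq:rankone}
\ip{ab^*}{a'b'^*}=\re(a^*a'\,b'^*b).
\end{equation}
We put
\[
\ell=k-1,\qquad d=k(n+1)-2.
\]
The symbol $\sum_i$ denotes a sum over the $\ell$ standard imaginary units $i$ of $\K$.

Let $\Sigma$ be a hypersurface of one of the two kinds allowed in Theorem \ref{Res:stable}, with $H\geq0$. Its preimage $\tilde\Sigma$ in the unit sphere has dimension $d$. Denote by $x$, $N$ and $A$ the position, the unit normal and the shape operator of $\tilde\Sigma$. We have $x^*N=0$, and $N(xu)=N(x)u$ for unit scalars $u$. Hence the vectors $xi$ and $Ni$ are tangent and orthonormal, and for every tangent vector $X$
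\begin{equation}\label{Eq:fiber}
A(xi)=Ni,\qquad x^*X=\sum_i i\ip X{xi},\qquad N^*X=\sum_i i\ip X{Ni}.
\end{equation}
It follows that $\tr A=H$ and that $s:=|A|^2=|A_\Sigma|^2+2\ell$. Since $H$ is constant,
\begin{equation}\label{Eq:laplace}
\Delta x=-d\,x-HN,\qquad \Delta N=-sN-Hx.
\end{equation}

From now on $\int$ denotes the \emph{average} over $\tilde\Sigma$, and $\bar s=\int s$. Functions on $\Sigma$ are identified with functions on $\tilde\Sigma$ which are constant on the Hopf fibers. The Einstein constant of $M$ is $d+2\ell$, so stability concerns the form
\[
Q(f)=\int|\nabla f|^2-(s+d)f^2.
\]
For functions with vector or matrix values, $Q$ is summed over the real components.

\begin{Rem}\label{Rem:singular}
The singular set causes no difficulty. Fix $\psi\in C_c^\infty(\Sigma)$ with $\int\psi=1$. Testing stability with $\chi_j-(\int\chi_j)\psi$ and using Fatou's lemma gives $s\in L^1$. Testing with $\chi_jf-(\int\chi_jf)\psi$ then gives $Q(f)\geq0$ for every bounded smooth $f$ on $\Sigma$ with $\nabla f\in L^2$ and $\int f=0$. Applying this to locally constant functions, we see that $\Sigma$ is connected. Hence so is $\tilde\Sigma$. The same cutoff functions give $\int\dv X=0$ for every smooth tangent field $X\in L^2(\tilde\Sigma)$ with $\dv X\in L^1$.

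All test functions below are polynomials in $x$ and $N$. All vector fields are bounded by a multiple of $1+|A|$, and their divergences by a multiple of $1+s$. So we may compute as if $\tilde\Sigma$ were closed.
\end{Rem}

The geodesic sphere of radius $r$ lifts to $S^\ell(\cos r)\times S^{d-\ell}(\sin r)$. Let $b_0=b_0(H)>0$ be the value of $\tan r$ for which its mean curvature is $H$, and let $s_0=s_0(H)$ be the corresponding value of $s$. Then
\begin{equation}\label{Eq:ball}
H=\frac{d-\ell}{b_0}-\ell b_0,\qquad s_0=\frac{d-\ell}{b_0^2}+\ell b_0^2=d+H\Big(\frac1{b_0}-b_0\Big).
\end{equation}

\subsection{Integral inequalities}

\begin{Lemme}\label{Lemma:yano}
If $H\geq0$, then $\bar s\geq s_0(H)$.
\end{Lemme}

\begin{proof}
Fix an imaginary unit $i$. Let $\xi=Ni$, and let $\phi X$ be the tangential part of $Xi$. Then $\phi$ is skew and $\nabla_X\xi=\phi AX$, so $\dv\xi=0$. The operator $\phi$ vanishes on $xi$ and $Ni$, and is a complex structure on their orthogonal complement $\mathcal H_i$ in $T\tilde\Sigma$. Let $A_i$ be the compression of $A$ to $\mathcal H_i$, and write $A\xi=xi+\alpha_i\xi+W_i$ with $W_i\in\mathcal H_i$. We have
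\[
s=|A_i|^2+2+\alpha_i^2+2|W_i|^2,\qquad \tr(\phi A\phi A)=-|A_i|^2+\tfrac12|[\phi,A_i]|^2.
\]
Yano's formula for a divergence free field reads $\dv(\nabla_\xi\xi)=\Ric_{\tilde\Sigma}(\xi,\xi)+\tr(\nabla\xi\circ\nabla\xi)$. By the Gauss equation, $\Ric_{\tilde\Sigma}(\xi,\xi)=d-1+H\alpha_i-|A\xi|^2$. Therefore
\begin{equation}\label{Eq:yano}
\dv(\phi W_i)=d+H\alpha_i-s+|W_i|^2+\tfrac12|[\phi,A_i]|^2.
\end{equation}
Put $\alpha=\frac1\ell\sum_i\alpha_i$ and $\alpha_0=1/b_0-b_0$. Integrating \eqref{Eq:yano} and using \eqref{Eq:ball} gives
\begin{equation}\label{Eq:yano1}
\bar s\geq s_0+H\int(\alpha-\alpha_0).
\end{equation}
On the other hand, \eqref{Eq:fiber} and the Cauchy--Schwarz inequality give
\[
s\geq2\ell+\ell\alpha^2+\frac{(H-\ell\alpha)^2}{d-2\ell}.
\]
The right side is convex in $\alpha$. At $\alpha_0$ it has value $s_0$ and derivative $-2\ell b_0$. Hence
\begin{equation}\label{Eq:yano2}
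\bar s\geq s_0-2\ell b_0\int(\alpha-\alpha_0).
\end{equation}
Whatever the sign of $\int(\alpha-\alpha_0)$, one of \eqref{Eq:yano1} and \eqref{Eq:yano2} proves the lemma.
\end{proof}

Until the proof of Theorem \ref{Res:stable} is complete, we assume $H>0$.

\begin{Def}
The \textbf{moment matrices} of $\Sigma$ are
\[
P=\int xx^*,\qquad T=\int NN^*,\qquad Y=-\int xN^*.
\]
They satisfy $\tr P=\tr T=1$ and $\tr Y=0$.
\end{Def}

\begin{Lemme}\label{Lemma:moments}
The matrix $Y$ is Hermitian, $T$ is positive definite, and
\begin{align}
(d+1)P+T-HY&=k\,\mathrm{Id},\label{Eq:linear}\\
\int(s-d)\,xN^*&=H(T-P).\label{Eq:green}
\end{align}
\end{Lemme}

\begin{proof}
By \eqref{Eq:laplace}, the identity $\int x\,\Delta x^*=\int\Delta x\,x^*$ says that $HY=HY^*$. The identity $\int x\,\Delta N^*=\int\Delta x\,N^*$ is \eqref{Eq:green}. The sum of $uu^*$ over any real orthonormal basis of $\K^{n+1}$ is $k\,\mathrm{Id}$. So
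\[
\Delta(xx^*)=-2d\,xx^*-H(xN^*+Nx^*)+2(k\,\mathrm{Id}-xx^*-NN^*),
\]
and integration gives \eqref{Eq:linear}. Finally, if $\ip{Ta}a=0$, then $N^*a\equiv0$, and \eqref{Eq:laplace} gives $x^*a\equiv0$. By \eqref{Eq:linear}, $a=0$.
\end{proof}

\begin{Lemme}\label{Lemma:tests}
For every $a\in\K^{n+1}$,
\begin{equation}\label{Eq:first}
(3d-\bar s)|Ya|^2\geq H\ip{Ya}a+2\ell\ip{Ta}a+2H\ip{(T-P)a}{Ya}.
\end{equation}
In particular $Y$ is invertible. Moreover, for $c\in\R$ put
\[
D=T+cP,\qquad B=Y^{-1}D,\qquad z=cx+B^*N,\qquad\Psi=NN^*+xz^*.
\]
Then $\int\Psi=0$ and
\begin{equation}\label{Eq:second}
0\leq Q(\Psi)=(1-c^2)(\bar s-d)+H\tr(DY^{-1}D)-2\sum_i\int|A(Ni)+zi|^2.
\end{equation}
\end{Lemme}

\begin{proof}
Let $\sum_e$ denote the sum over an orthonormal tangent frame containing the vectors $xi$. Let $z$ be any function with values in $\K$ or $\K^{n+1}$ such that $z(xu)=z(x)u$ for unit scalars $u$. By \eqref{Eq:rankone} and \eqref{Eq:fiber}, the product $\ip{ez^*}{x(\partial_ez)^*}$ equals $-|z|^2$ for $e=xi$ and vanishes for the other vectors of the frame. Hence
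\begin{equation}\label{Eq:energy}
|\nabla(xz^*)|^2=(d-2\ell)|z|^2+|\nabla z|^2.
\end{equation}
Taking $z=a^*N$ and using \eqref{Eq:laplace}, we get $Q(xN^*a)=-H\ip{Ya}a-2\ell\ip{Ta}a$. The function $xN^*a+Ya$ is constant on the fibers and has mean zero. By \eqref{Eq:green}, $\int(s+d)xN^*=H(T-P)-2dY$. Thus
\[
0\leq Q(xN^*a+Ya)=Q(xN^*a)-2\ip{H(T-P)a-2dYa}{Ya}-(\bar s+d)|Ya|^2,
\]
which is \eqref{Eq:first}. If $Ya=0$, then \eqref{Eq:first} gives $\ip{Ta}a\leq0$, so $a=0$.

Now let $z=cx+B^*N$. Then $\Psi$ is constant on the fibers, $\int\Psi=D-YB=0$, and $|\Psi|^2=1+|z|^2$. We have
\[
\partial_e(NN^*)=(Ae)N^*+N(Ae)^*,\qquad\partial_e(xz^*)=ez^*+x(\partial_ez)^*.
\]
From \eqref{Eq:rankone}, \eqref{Eq:fiber} and $\sum_e(Ae)^*e=H$ we obtain
\begin{align*}
|\nabla(NN^*)|^2&=2s-2\sum_i|A(Ni)|^2,&
\sum_e\ip{(Ae)N^*}{ez^*}&=H\ip zN,\\
\sum_e\ip{(Ae)N^*}{x(\partial_ez)^*}&=-\sum_i\ip{\partial_{Ni}z}{Ni},&
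\sum_e\ip{N(Ae)^*}{ez^*}&=-\sum_i\ip{zi}{A(Ni)}.
\end{align*}
The remaining mixed product vanishes because $N^*x=0$. The field $Ni$ is divergence free, so
\[
\int\ip{\partial_{Ni}z}{Ni}=-\int\ip z{(A(Ni))i}=\int\ip{zi}{A(Ni)}.
\]
Adding these terms to \eqref{Eq:energy} and completing the square gives
\begin{equation}\label{Eq:square}
Q(\Psi)=\int\Big(s-d+|\nabla z|^2-s|z|^2+2H\ip zN-2\sum_i|A(Ni)+zi|^2\Big).
\end{equation}
By \eqref{Eq:laplace}, $\Delta z+sz=c(s-d)x-cHN-HB^*x$. Pairing with $-z$ and using \eqref{Eq:green}, we find
\[
\int|\nabla z|^2-s|z|^2=-c^2(\bar s-d)+2cH\tr(BP)-H\tr(B^*YB).
\]
Also $\int\ip zN=\tr(BT)$. Since $\tr(BD)=\tr(B^*YB)=\tr(DY^{-1}D)$, formula \eqref{Eq:square} becomes \eqref{Eq:second}.
\end{proof}

\subsection{The signature of the moment matrix}

The matrix $Y$ is invertible and traceless, so it has at least one positive eigenvalue. Multiplicities are counted over $\K$.

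\begin{Lemme}\label{Lemma:one}
If $Y$ has exactly one positive eigenvalue, then $\Sigma$ is a geodesic sphere.
\end{Lemme}

\begin{proof}
Choose an orthonormal basis in which $Y$ is diagonal, with entries $y_1>0$ and $y_j<0$ for $j\geq2$. As $\tr Y=0$, we have $y_1>|y_j|$ for $j\geq 2$. Take $c=-1$ in Lemma \ref{Lemma:tests}, so that $\tr D=0$. Choose $\beta\in\R$ such that $D'=D+\beta Y$ has $D'_{11}=0$. Then
\[
\tr(DY^{-1}D)=\tr(D'Y^{-1}D')=\sum_{j\geq2}|D'_{1j}|^2\Big(\frac1{y_1}-\frac1{|y_j|}\Big)-\sum_{j,m\geq2}\frac{|D'_{jm}|^2}{|y_m|}.
\]
This is negative unless $D'=0$. So \eqref{Eq:second} forces $D=-\beta Y$, $z=-x-\beta N$, $Q(\Psi)=0$, and
\begin{equation}\label{Eq:hopf}
A(Ni)=xi+\beta Ni\quad\text{for every imaginary unit }i.
\end{equation}

Each real component of $\Psi=NN^*-xx^*-\beta xN^*$ now minimizes $Q$ among the functions on $\Sigma$ with mean zero. Hence $\Lambda=(\Delta+s+d)\Psi$ is a constant matrix. With $E=A^2-\beta A-\mathrm{Id}$, formula \eqref{Eq:laplace} gives
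\[
\Lambda=-(\tr E)(xx^*+NN^*)+2\sum_e(Ee)e^*,\qquad\tr E=s-d-\beta H.
\]
Thus $\Lambda$ is Hermitian and traceless. By \eqref{Eq:fiber} and \eqref{Eq:hopf}, $E$ vanishes on all the vectors $xi$ and $Ni$. Their orthogonal complement $\mathcal H$ in $T\tilde\Sigma$ is the $\K$-orthogonal complement of $x$ and $N$, and $A$ preserves it. It follows that $\Lambda x=-(\tr E)x$ at every point of $\tilde\Sigma$. A hypersurface of the sphere is not contained in finitely many proper $\K$-subspaces. So $\Lambda$ is a multiple of the identity, and therefore $\Lambda=0$ and $\tr E=0$.

In \eqref{Eq:yano} we now have $W_i=0$, $\alpha_i=\beta$ and $s=d+\beta H$. So $[\phi,A_i]=0$ for each $i$, and $A$ is $\K$-linear on $\mathcal H$. For $X\in\mathcal H$, using a frame adapted to $\mathcal H$, we get
\[
0=\Lambda X=2\sum_e(Ee)e^*X=2k\,EX.
\]
Hence $E=0$.

Write $\beta=\cot r-\tan r$ with $0<r<\pi/2$. The principal curvatures of $\tilde\Sigma$ are $-\tan r$ and $\cot r$, and both occur by \eqref{Eq:hopf}. A connected hypersurface of the sphere with two constant principal curvatures is an open part of a product of round spheres \cite[Theorem 3.29]{CR}. So there is a real orthogonal splitting $\K^{n+1}=U_1\oplus U_2$ such that
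\[
x=u_1\cos r+u_2\sin r,\qquad N=-u_1\sin r+u_2\cos r,
\]
with unit vectors $u_j\in U_j$. The space $U_j$ is spanned by the values of $u_j$, and the set of these values is invariant under unit scalars. So $U_1$ and $U_2$ are $\K$-subspaces, and $\Sigma$ lies in the boundary of a tube.

If $\Sigma$ is closed, it covers this boundary. If $\Sigma$ comes from an isoperimetric region, the region is one of the two components of the complement of this boundary, so $\Sigma$ is all of it. In both cases $Y=\sin r\cos r\int(u_1u_1^*-u_2u_2^*)$ is positive on $U_1$. Hence $\dim_\K U_1=1$ and the tube is a geodesic ball. Its boundary is simply connected, so the covering is trivial.
\end{proof}

To treat the other signatures we need some notation. Put $\lambda=H/(d+1)$, and for $b>0$
\begin{align*}
\cR(b)&=\frac{d-\ell-Hb-\ell b^2}{k}=\frac{(b_0-b)\big(H+\ell(b+b_0)\big)}{k},\\
\Gamma(b)&=H+2\ell b-2k\lambda.
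\end{align*}
Note that $\Gamma>0$, because $2k<d+1$. For $R\in\R$ define
\begin{align}
F(b,R)&=(H-2b)\cR(b)+\Gamma(b)\big(R-\cR(b)\big)\label{Eq:F1}\\
&=(H-2b)R+2k(b-\lambda)\big(R-\cR(b)\big)\label{Eq:F2}\\
&=\Gamma(b)R-2k(b-\lambda)\cR(b).\label{Eq:F3}
\end{align}
The next lemma is an elementary statement about real numbers. It is here that the constant $H_*$ enters.

\begin{Lemme}\label{Lemma:numbers}
Let $0<b_2\leq b_1\leq b_0$ and $R_j\geq\cR(b_j)$ for $j=1,2$. Put $C=1+b_1b_2$ and $F_j=F(b_j,R_j)$. If
\begin{equation}\label{Eq:system}
R_1R_2\geq C^2,\qquad F_1\leq0,\qquad CF_1+R_1F_2\leq0,
\end{equation}
then $H\leq H_*$.
\end{Lemme}

\begin{proof}
Suppose that $H>H_*$. Put $h=H/2$, $L=1+h^2$ and $R_h=\cR(h)$. The inequality $H>H_*$ is equivalent to $R_h<L$. Since $n\geq3$, we have $h^2>3/5$ and $d\geq6$ if $k=2$, while $h^2>7/9$ and $d\geq14$ if $k=4$. In both cases
\begin{equation}\label{Eq:constants}
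R_h<L\leq\tfrac83h^2,\qquad h\Gamma(h)=2kh^2\,\frac{d-1}{d+1}\geq\ell L.
\end{equation}
We also note that
\begin{equation}\label{Eq:taylor}
\cR(h+\delta)=R_h-2h\delta-\tfrac\ell k\delta^2,\qquad\tfrac12\leq\tfrac\ell k<1.
\end{equation}
Since $\cR(b_j)\geq0$, the first inequality in \eqref{Eq:system} shows that $R_1,R_2>0$.

\emph{Step 1: we replace $b_1$ by a number $b'$ with $\cR(b')=R_1$.} If $b_1<h$, then \eqref{Eq:F1} and $R_1>0$ would give $F_1>0$. So $b_1=h+\delta_1$ with $\delta_1\geq0$. From $F_1\leq0$ and \eqref{Eq:constants},
\[
R_1-\cR(b_1)\leq2\delta_1\cR(b_1)/\Gamma(b_1)\leq2h\delta_1.
\]
By \eqref{Eq:taylor}, $R_1\leq R_h$. Hence there is $b'=h+\delta\in[h,b_1]$ with $\cR(b')=R_1$, and $R_1-\cR(b_1)\geq2h(\delta_1-\delta)$. Put $\theta=(\delta_1-\delta)/h$. By \eqref{Eq:constants},
\[
2k(b_1-\lambda)=\Gamma(h)+2k\delta_1\geq\frac Lh\Big(1+\frac{\delta_1}h\Big).
\]
So \eqref{Eq:F2} and $R_1<L$ give
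\[
0\leq-\frac{F_1}{R_1}\leq2\delta_1-2\Big(1+\frac{\delta_1}h\Big)(\delta_1-\delta)=2\delta-2\delta_1\theta\leq2\delta(1-\theta).
\]
The number $K=1+b'b_2$ satisfies $K\leq C\leq(1+\theta)K$. Therefore \eqref{Eq:system} implies
\begin{equation}\label{Eq:reduced}
R_1R_2\geq K^2,\qquad F_2\leq2\delta K.
\end{equation}

\emph{Step 2: we eliminate $R_2$.} Put $u=h\delta\geq0$, $w=h(h-b_2)<h^2$, $a=R_1>0$ and $c=\cR(b_2)\geq0$. Then
\[
a=R_h-2u-\frac{\ell u^2}{kh^2},\qquad c=R_h+2w-\frac{\ell w^2}{kh^2},\qquad K=L+u-w-\frac{uw}{h^2}.
\]
In particular $2u<R_h$, and $c\geq R_h$ if $w\geq0$. By \eqref{Eq:F1}, the second inequality in \eqref{Eq:reduced} reads
\begin{equation}\label{Eq:reduced2}
2wc+h\Gamma(b_2)(R_2-c)\leq2uK.
\end{equation}
Hence $wc\leq uK$.

We claim that $L-2w\geq a$. This is clear if $w\leq u$. If $w>u$, then $K<L$ and $c\geq R_h$. So $w\leq uL/R_h$, and $L-2w\geq(L/R_h)(R_h-2u)\geq a$, as claimed.

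It follows that $h\Gamma(b_2)=h\Gamma(h)-2\ell w\geq\ell(L-2w)\geq a$. Since $R_2\geq c$ and $aR_2\geq K^2$, inequality \eqref{Eq:reduced2} gives
\[
\Phi:=K^2-ac-2uK+2wc\leq0.
\]

\emph{Step 3: in fact $\Phi>0$.} We use the identity
\begin{equation}\label{Eq:Phi}
\Phi=(K-c)(K+c-2u)+c(c-a-2u+2w).
\end{equation}

Suppose first that $w<0$, and put $\varepsilon=R_h-c\geq2|w|$. Since $K\geq L+u+|w|$, we have $K-c>\varepsilon+|w|$ and $K+c-2u>c+L/2>\frac32c$. Also $c-a-2u+2w\geq-\varepsilon-2|w|$. So \eqref{Eq:Phi} gives $\Phi>\frac c2(\varepsilon-|w|)\geq0$.

Suppose next that $w\geq0$ and $K>c$. Then $c\geq R_h\geq a+2u$, and \eqref{Eq:Phi} gives $\Phi>0$ at once.

Suppose finally that $w\geq0$ and $K\leq c$. Then $wc\leq uK$ gives $u\geq w$. The number $\mu=(a+c)/2$ satisfies $0<\mu<L-(u-w)-uw/(2h^2)$. Hence
\[
K-\mu>2(u-w)-\frac{uw}{2h^2},\qquad K+\mu\leq c+\mu\leq2L+2h^2<8h^2,\qquad\frac{c-a}2\geq u+w.
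\]
Therefore
\[
K^2-ac=(K-\mu)(K+\mu)+\Big(\frac{c-a}2\Big)^2>2(u-w)K-4uw+(u+w)^2\geq2(u-w)K.
\]
So $\Phi>2w(c-K)\geq0$. Each case contradicts Step 2.
\end{proof}

\begin{Lemme}\label{Lemma:two}
If $Y$ has at least two positive eigenvalues, then $H\leq H_*$.
\end{Lemme}

\begin{proof}
\emph{Step 1: $\bar s<3d$.} Otherwise \eqref{Eq:first} gives $\ip{Pa}a>1/2$ for every unit eigenvector $a$ of $Y$ with positive eigenvalue. This cannot hold for two $\K$-orthogonal vectors, because $P\geq0$ and $\tr P=1$. By Lemma \ref{Lemma:yano} and \eqref{Eq:ball} we deduce
\begin{equation}\label{Eq:b0}
3b_0^2>\frac{d-\ell}d.
\end{equation}

\emph{Step 2: simultaneous diagonalization.} Let $f_j$ be an orthonormal eigenbasis of the matrix $T^{-1/2}YT^{-1/2}$, with eigenvalues $\rho_j\neq0$. At least two of them are positive. Let $0<\rho_1\leq\rho_2$ be the two smallest positive ones. Put $u_j=T^{1/2}f_j$ and $\tau_j=|u_j|^2>0$. Then
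\[
T=\sum u_ju_j^*,\qquad Y=\sum\rho_ju_ju_j^*,\qquad P\geq YT^{-1}Y=\sum\rho_j^2u_ju_j^*.
\]
The inequality holds because $P-YT^{-1}Y=\int(x+YT^{-1}N)(x+YT^{-1}N)^*$. Taking traces,
\begin{equation}\label{Eq:traces}
\sum\tau_j=1,\qquad\sum\tau_j\rho_j=0,\qquad\sum\tau_j\rho_j^2\leq1.
\end{equation}
Whenever $\rho_j>0$, define
\[
b_j=\frac1{\rho_j},\qquad R_j=\frac1{\tau_j\rho_j^2}-1-b_j^2,\qquad\beta_j=b_j-\frac1{b_j},\qquad F_j=F(b_j,R_j).
\]
Put also $C=1+b_1b_2$.

By \eqref{Eq:traces}, the real vectors $(\sqrt{\tau_j})_j$ and $(\sqrt{\tau_j}\rho_j)_j$ are orthogonal and have length at most one. So the matrix $\big(\delta_{jm}-\sqrt{\tau_j\tau_m}(1+\rho_j\rho_m)\big)$ is positive semidefinite. Dividing its $j$-th row and column by $\sqrt{\tau_j}\rho_j$, we obtain
\begin{equation}\label{Eq:gram}
R_j\geq0,\qquad R_1R_2\geq C^2.
\end{equation}

For $\rho_j>0$ we apply \eqref{Eq:first} to $a=T^{-1/2}f_j$. We have $Ta=u_j$, $Ya=\rho_ju_j$ and $\ip a{u_j}=1$. Moreover $(d+1)Pa=ka+(H\rho_j-1)u_j$ by \eqref{Eq:linear}. Using
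\begin{equation}\label{Eq:conicpoly}
d+1-Hb+b^2=k\big(\cR(b)+1+b^2\big),
\end{equation}
we find $\ip{Pa}{u_j}/(\tau_j\rho_j^2)=1+k(R_j-\cR(b_j))/(d+1)$. Multiplying \eqref{Eq:first} by $b_j/(\tau_j\rho_j^2)$ therefore gives
\[
(3d-\bar s)b_j\geq(H+2\ell b_j)(R_j+1+b_j^2)+2H(b_j^2-1)-2k\lambda\big(R_j-\cR(b_j)\big).
\]
The right side equals $2db_j+H(b_j^2-1)+F_j$. Thus
\begin{equation}\label{Eq:lower}
d-\bar s\geq H\beta_j+\frac{F_j}{b_j}.
\end{equation}

\emph{Step 3: $b_j\leq b_0$ and $R_j\geq\cR(b_j)$ whenever $\rho_j>0$.} Suppose that some $b=b_j$ exceeds $b_0$. Lemma \ref{Lemma:yano} gives $d-\bar s\leq H(b_0-1/b_0)$. By \eqref{Eq:F3} and $R_j\geq0$,
\[
F_j\geq2(b-\lambda)(b-b_0)\big(H+\ell(b+b_0)\big).
\]
Insert both inequalities in \eqref{Eq:lower} and multiply by $b/(b-b_0)$. This yields
\[
H\Big(b+\frac1{b_0}\Big)\leq2(\lambda-b)\big(H+\ell(b+b_0)\big).
\]
So $b<\lambda$, and $2(\lambda-b)(b+b_0)\leq4b(\lambda-b)\leq\lambda^2$. Dividing by $H$, we get
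\[
3b_0+\frac1{b_0}<3b+\frac1{b_0}\leq\lambda\Big(2+\frac\ell{d+1}\Big).
\]
Now $\lambda b_0<(d-\ell)/(d+1)$ by \eqref{Eq:ball}. Together with \eqref{Eq:b0} this gives
\[
\frac{2d-\ell}d<3b_0^2+1<\frac{(d-\ell)(2d+2+\ell)}{(d+1)^2}<\frac{2d-\ell}{d+1},
\]
which is absurd. Hence $b_j\leq b_0$.

By \eqref{Eq:conicpoly}, the number $\omega_j=(d+1)\rho_j^2-H\rho_j+1$ is then positive when $\rho_j>0$. It is obviously positive when $\rho_j<0$. From \eqref{Eq:linear} and Step 2 we have $\sum\omega_ju_ju_j^*\leq k\,\mathrm{Id}$. So $\omega_j\tau_j\leq k$ for each $j$. For $\rho_j>0$ this says, again by \eqref{Eq:conicpoly}, that $R_j\geq\cR(b_j)$.

\emph{Step 4: an upper bound for $d-\bar s$.} Taking $c=0$ in \eqref{Eq:second} gives
\[
d-\bar s\leq H\tr(TY^{-1}T)=H\sum\frac{\tau_j}{\rho_j}.
\]
For every real $t$ and every $j\neq1$ we have $\tau_j(1+t\rho_j)^2(\rho_2/\rho_j-1)\leq0$. Put $\sigma=\tau_1(\rho_2/\rho_1-1)\geq0$. Summing over all $j$ and using \eqref{Eq:traces}, we get
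\[
\rho_2\sum\frac{\tau_j}{\rho_j}\leq1-\rho_2^2+(t-\rho_2)^2+\sigma(1+t\rho_1)^2.
\]
The minimum over $t$ of the sum of the last two terms is $\sigma(1+\rho_1\rho_2)^2/(1+\sigma\rho_1^2)$. Since $\beta_1-\beta_2=(\rho_2-\rho_1)(1+\rho_1\rho_2)/(\rho_1\rho_2)$, we obtain
\begin{equation}\label{Eq:upper}
d-\bar s\leq H\big(p\beta_1+(1-p)\beta_2\big),\qquad p=\frac{\tau_1(1+\rho_1\rho_2)}{1+\sigma\rho_1^2}=\frac{b_1C}{b_1C+b_2R_1}\in(0,1).
\end{equation}

As $\beta_2\leq\beta_1$, comparing \eqref{Eq:upper} with \eqref{Eq:lower} for $j=1$ gives $F_1\leq0$. Averaging \eqref{Eq:lower} for $j=1,2$ with weights $p$ and $1-p$, and comparing again, gives $CF_1+R_1F_2\leq0$. Together with \eqref{Eq:gram} and Step 3, these are the hypotheses of Lemma \ref{Lemma:numbers}.
\end{proof}

\subsection{Conclusion of the proofs}

We can now prove Theorem \ref{Res:stable}.

\begin{proof}
If $H>H_*$, then $Y$ has exactly one positive eigenvalue by Lemma \ref{Lemma:two}. By Lemma \ref{Lemma:one}, $\Sigma$ is a geodesic sphere.

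The last assertion is a standard computation, compare \cite{BCE}. The boundary of the tube of radius $r$ around $\K P^1$ lifts to $S^p(\cos r)\times S^q(\sin r)$, with $p=2k-1$ and $q=k(n-1)-1$. The eigenvalues of $-\Delta-s-d$ are
\[
\frac{j(j+p-1)-p}{\cos^2r}+\frac{m(m+q-1)-q}{\sin^2r},\qquad j,m\geq0.
\]
Functions which are constant on the fibers involve only the pairs with $j+m$ even. So the hypersurface is stable when $q/(p+2)\leq\tan^2r\leq(q+2)/p$. At the left endpoint its mean curvature is $q\cot r-p\tan r=2\tan r=H_*$.
\end{proof}

It remains to bound the mean curvature of an isoperimetric region from below. Put $\kappa=d-\ell=kn-1$ and $a(r)=\sin^\kappa r\cos^\ell r$. The geodesic sphere of radius $r$ has mean curvature $H(r)=a'(r)/a(r)$, which decreases from $+\infty$ to $0$ on an interval $(0,r_0]$. Define $\Theta:[0,\infty)\to[0,\infty)$ by
\[
\Theta(H(r))=\frac1{a(r)}\int_r^{r_0}a(t)\,\mathrm dt.
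\]
Since $H'(r)=-(d+s_0)$, the function $\Theta$ is increasing and satisfies
\begin{equation}\label{Eq:Theta}
\Theta'(H)=\frac{1+H\Theta(H)}{d+s_0(H)},\qquad\Theta(0)=0.
\end{equation}

\begin{Lemme}\label{Lemma:monotone}
An isoperimetric region of volume $v\in(0,\frac12)$ has mean curvature $H\geq0$, and
\[
v+I(v)\,\Theta(H)\geq\tfrac12.
\]
\end{Lemme}

\begin{proof}
By Theorem \ref{Thm:classical}(iii), the right derivative $I'_+$ is nonnegative and nonincreasing on $(0,\frac12)$. Deform an isoperimetric region of volume $v$ with initial normal speed $\chi_j$, and express the perimeter as a function $I_j$ of the volume. Then $I_j\geq I$ near $v$, and the variation formulas give
\[
I_j(v)=I(v),\qquad I_j'(v)=H,\qquad I(v)I_j''(v)=\frac{Q(\chi_j)}{(\int\chi_j)^2}\longrightarrow-(\bar s+d).
\]
Hence $H\geq I'_+(v)\geq0$. At almost every $v$ the function $I'_+$ is differentiable. There $H=I'(v)$, and Lemma \ref{Lemma:yano} gives
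\[
I\,I''\leq-\big(d+s_0(I')\big).
\]
Consider the right continuous function $\mathfrak m(v)=v+I(v)\Theta(I'_+(v))$. The singular part of its derivative is nonpositive, because $\Theta\circ I'_+$ is nonincreasing. Its absolutely continuous part is $1+I'\Theta(I')+II''\Theta'(I')$, which is nonpositive by \eqref{Eq:Theta}. So $\mathfrak m(v)\geq\mathfrak m(v')\geq v'$ for all $v'\in(v,\frac12)$. We conclude by letting $v'\to\frac12$ and using $H\geq I'_+(v)$.
\end{proof}

We turn to Theorem \ref{Res:iso}.

\begin{proof}
By taking complements it suffices to treat $v\leq v_\K$. Let $\mathcal B$ be a geodesic ball of volume $v_\K$. We will check that
\begin{equation}\label{Eq:goal}
v_\K+\Per(\mathcal B)\,\Theta(H_*)<\tfrac12.
\end{equation}
Since $I(v)\leq I(v_\K)\leq\Per(\mathcal B)$, Lemma \ref{Lemma:monotone} then shows that every isoperimetric region of volume $v$ has $H>H_*$. By Theorem \ref{Res:stable} its boundary is a geodesic sphere. In the proof of Lemma \ref{Lemma:one} the outer normal points away from the center of this sphere, so the region is the ball. Isoperimetric regions exist, and balls of equal volume are congruent, so the theorem follows.

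To estimate $\Theta$, put $u=\sqrt\kappa/b_0\geq\sqrt\ell$ and $\eta=H/\sqrt\kappa=u-\ell/u$. Then
\[
d+s_0=(\kappa+u^2)(1+\ell/u^2)\geq d\,(1+\ell/u^2).
\]
By \eqref{Eq:Theta} and $\kappa\leq d$, the function $\vartheta(\eta)=\frac d{\sqrt\kappa}\Theta(\sqrt\kappa\,\eta)$ satisfies
\[
\vartheta'\leq\frac{1+\eta\vartheta}{1+\ell/u^2},\qquad\vartheta(0)=0.
\]
So it is at most the solution of the corresponding equation, which is
\[
\vartheta_\infty(\eta)=u^{-\ell}e^{u^2/2}\int_{\sqrt\ell}^ut^\ell e^{-t^2/2}\,\mathrm dt.
\]
The equation shows that $\vartheta'_\infty$ is increasing, so $\vartheta_\infty$ is convex. We have $H_*/\sqrt\kappa=\eta_*\sqrt{(\kappa-k)/\kappa}$, where $\eta_*=2/\sqrt{2k+1}$. Since $\vartheta_\infty(0)=0$, convexity gives
\begin{equation}\label{Eq:ThetaBound}
\Theta(H_*)\leq\frac{\sqrt{\kappa-k}}d\,\vartheta_\infty(\eta_*).
\end{equation}

\emph{The complex case.} Here $\eta_*$ corresponds to $u=(1+\sqrt6)/\sqrt5>1.54$, for which $(u^2-1)/2=(1+\sqrt6)/5<\log2$. So
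\[
\vartheta_\infty(\eta_*)=\frac{e^{(u^2-1)/2}-1}u<0.65.
\]
A ball of radius $r$ has volume $v=\sin^{2n}r$ and perimeter $2nv\sqrt{v^{-1/n}-1}$. Put $t=\log(1/v_\C)<3/2$. Since $e^{t/n}-1\leq t/(n-t)$,
\[
\Per(\mathcal B)\frac{\sqrt{\kappa-k}}d=v_\C\sqrt{(2n-3)(e^{t/n}-1)}\leq v_\C\sqrt{2t}<0.23\sqrt3<0.4.
\]
By \eqref{Eq:ThetaBound}, the left side of \eqref{Eq:goal} is less than $0.23+0.4\cdot0.65=0.49$.

\emph{The quaternionic case.} Here $u=(1+\sqrt{28})/3$, so $4.39<u^2<4.4$ and $u^3>9.22$. Since $e^{0.7}<2.014$,
\[
\vartheta_\infty(\eta_*)=\frac{5e^{(u^2-3)/2}-u^2-2}{u^3}<0.4.
\]
With $t=2n\cos^2r$, a ball of radius $r$ has volume $v=(1+t)(1-\frac t{2n})^{2n}\leq(1+t)e^{-t}$ and perimeter $(4n+2)\,v\,\frac t{1+t}\cot r$. As $\frac72e^{-5/2}<0.3$, the ball $\mathcal B$ has $t<5/2$. Hence $(4n-5)\cot^2r=(4n-5)t/(2n-t)<5$, and
\[
\Per(\mathcal B)\frac{\sqrt{\kappa-k}}d<0.3\cdot\tfrac57\sqrt5<0.48.
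\]
The left side of \eqref{Eq:goal} is less than $0.3+0.48\cdot0.4=0.492$.
\end{proof}

Finally we prove Corollary \ref{Cor:gauss}.

\begin{proof}
Let $\gamma$ be the standard Gaussian measure. Put $J(v)=v\sqrt{2\log(1/v)}$ on $(0,0.23)$ and $J=0$ elsewhere, so that $J$ is lower semicontinuous. By Theorem \ref{Res:iso}, the profile of $\C P^n$ is at least $\sqrt{2n}\,J$. Let $\gamma_n$ be the image of the uniform probability measure of $S^{2n+1}$ under $\pi_n(x)=\sqrt{2n}\,(x_1,\dots,x_m)$. By the classical Poincar\'e limit, $\gamma_n\to\gamma$ in total variation.

Let $f:\C^m\to[0,1]$ be smooth, Lipschitz and invariant under multiplication by $e^{i\theta}$. Then $f\circ\pi_n$ descends to $\C P^n$, and its gradient has length at most $\sqrt{2n}\,|\nabla f|\circ\pi_n$. The coarea formula gives
\[
\int_{\C^m}|\nabla f|\,\mathrm d\gamma_n\geq\int_0^1J\big(\gamma_n\{f>t\}\big)\,\mathrm dt.
\]
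By Fatou's lemma the same inequality holds for $\gamma$. Apply it to the Ornstein--Uhlenbeck regularizations $f_\varepsilon$ of the indicator function of a circled set $E$. The left side is at most the Gaussian perimeter of $E$, and $\gamma\{f_\varepsilon>t\}\to\gamma(E)$ for $0<t<1$. Fatou's lemma again proves the inequality. The set $\{|z_1|>r\}$ has measure $e^{-r^2/2}$ and perimeter $re^{-r^2/2}$, so it gives equality.
\end{proof}

\begin{Rem}\label{Rem:final}
The constant $H_*$ is optimal, but the constants $v_\K$ are not. A numerical comparison of the explicit perimeters, which is not used above, indicates that for large $n$ the tubes around $\K P^1$ start to beat the balls near $v=0.37$ in $\C P^n$ and near $v=0.41$ in $\Hq P^n$. So Theorem \ref{Res:iso} covers more than half of the range in which balls can be optimal. For $v_\K<v<1-v_\K$ the conjecture is left open. By Lemmas \ref{Lemma:one} and \ref{Lemma:two}, a counterexample with $H>0$ must have $H\leq H_*$, and its matrix $Y$ must have at least two positive eigenvalues.
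\end{Rem}

\end{document}
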